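\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[left=25mm,right=25mm,top=24mm,bottom=25mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}

\def\fg{\mathfrak g}
\def\fu{\mathfrak u}
\def\fl{\mathfrak l}
\def\Q{\mathbb Q}
\def\K{\mathbb K}
\def\Z{\mathbb Z}
\def\I{\mathbb I}
\def\J{\mathbb J}
\def\bI{\I_\bullet}
\def\wI{\I_\circ}
\def\bIi{\I_{\bullet,i}}
\def\wItau{\I_{\circ,\tau}}
\def\fI{\I_{\circ,\tau}^{\mathrm{fin}}}
\def\bw{w_\bullet}
\def\bwi{w_{\bullet,i}}
\def\br{\mathbf r}
\def\U{\mathbf U}
\def\Ui{\mathbf U^\imath}
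\def\tU{\widetilde{\mathbf U}}
\def\tUi{\widetilde{\mathbf U}^\imath}
\def\TT{\mathbf T}
\def\tTT{\widetilde{\mathbf T}}
\def\tT{\widetilde{\mathscr T}}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\bA{\mathbf A}
\def\bB{\mathbf B}
\def\vs{\varsigma}
\def\ov{\overline}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\hd}{\operatorname{top}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dv}{\operatorname{\underline{dim}}}

\begin{document}
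\title[Faithfulness of $\mathrm i$braid group symmetries]{Faithfulness of $\mathrm i$braid group symmetries via star product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lu and Zhou constructed an action of the relative braid group on every universal iquantum group of symmetrizable Kac--Moody type. We determine its kernel. For an irreducible admissible Satake diagram the action is faithful, except in split finite type, where the kernel is generated by the full twist. In diagonal type this shows that Lusztig's braid group action on the quantum group of any symmetrizable Kac--Moody algebra is faithful. The main step is to compute, in split type, the leading term of the image of a generator under an arbitrary braid. It is the dual canonical basis vector attached to the cohomology of a spherical object over a preprojective algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
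\tableofcontents

\section{Introduction}

An admissible Satake diagram $(\I=\wI\sqcup\bI,\tau)$ determines a coideal subalgebra $\Ui$ of the Drinfeld--Jimbo quantum group $\U$, known as an iquantum group \cite{Let99,Ko14}. It is a central reduction of the universal iquantum group $\tUi$, which lies in the Drinfeld double $\tU$ \cite{LW22,WZ23}. Every quantum group is the iquantum group of a diagram of diagonal type.

The braid group of the Weyl group acts on $\U$ by Lusztig's automorphisms \cite{Lus93}. Kolb and Pellegrini \cite{KP11} predicted a similar action of the braid group of the relative Weyl group $W^\circ$ on $\Ui$. It was obtained by Wang and Zhang in finite type \cite{WZ23} and by Zhang in locally quasi-split type \cite{Z23}; see \cite{WZ25} for integral forms in quasi-split type. Lu and Zhou \cite{LZ26} have now constructed the homomorphism
\begin{equation}\label{eq:action}
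\Br(W^\circ)\longrightarrow\Aut(\tUi),\qquad \beta\longmapsto\tTT_\beta,
\end{equation}
for all admissible diagrams of symmetrizable Kac--Moody type. They also computed each generator in the star product model of Kolb and Yakimov \cite{KY21,KY26}.

These works do not say whether the symmetries satisfy relations beyond the braid relations. The question arises already for quantum groups. Kashiwara, Kim, Oh and Park \cite{KKOP25} proved that the braid group acts faithfully on the bosonic extension of a quantum group of finite type, and they record the faithfulness of Lusztig's action on $\U$ as unknown.

More is known for actions on categories. Spherical twists act faithfully in type $A$ \cite{KS02} and in type $ADE$ \cite{BT11}. The recent preprints \cite{OAI26a,OAI26b} introduce harmonic heights on cosets of finite type parabolic subgroups. With them, \cite{OAI26b} computes the stabilizer of a framing object over a fusion-labelled zigzag algebra, for every Artin group. We link such categorical actions to the star product, and thereby find the kernel of \eqref{eq:action} in every type.

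We now state our results. A Satake diagram is \emph{irreducible} if $\tau$ is transitive on the connected components of $\I$, and \emph{split} if $\bI=\emptyset$ and $\tau=\id$. The kernel for a general diagram is the product of the kernels for its irreducible components. We write $\Ui$ for the iquantum group with the distinguished parameter, on which $\tTT_\beta$ induces an automorphism $\TT_\beta$. If $W^\circ$ is finite, $\Delta\in\Br(W^\circ)$ is the positive lift of its longest element.

\begin{introtheorem}[Theorem~\ref{thm:kernel}]\label{thm:A}
Let $(\I=\wI\sqcup\bI,\tau)$ be an irreducible admissible Satake diagram of symmetrizable Kac--Moody type.
\begin{enumerate}
\item If the diagram is not split of finite type, then $\Br(W^\circ)$ acts faithfully on $\tUi$ and on $\Ui$.
\item If it is split of finite type, then the kernel of the action on $\tUi$ is $\langle\Delta^2\rangle$, and the kernel of the action on $\Ui$ is the center of $\Br(W^\circ)$.
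\end{enumerate}
\end{introtheorem}

The diagonal case answers the question recorded in \cite{KKOP25}.

\begin{introtheorem}[Theorem~\ref{thm:Lusztig}]\label{thm:B}
For every symmetrizable generalized Cartan matrix, Lusztig's action of $\Br(W)$ on $\U$ is faithful.
\end{introtheorem}

Both theorems rest on a formula in split type. There the Letzter map is a filtered linear isomorphism $\psi:\Ui\to\U^-$. The same braid group acts on the derived category of a preprojective algebra. A rigid module $H$ over this algebra, invariant under the folding automorphism, defines a canonical basis vector $b(H)\in\U^-$, with dual vector $b(H)^*$. Let $S_j$ be the semisimple module attached to a node $j$, and let $\sigma$ be the anti-involution of $\U^-$ fixing its generators.

\begin{introtheorem}[Theorem~\ref{thm:leading}]\label{thm:C}
In split symmetrizable Kac--Moody type, let $\beta$ be any braid and $j$ any node. Then $H=\bigoplus_mH^m(\beta S_j)$ is rigid, and the top degree component of $\psi(\TT_\beta(B_j))$ is a nonzero multiple of $\sigma(b(H)^*)$.
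\end{introtheorem}

To prove this, we renormalize the operators of Lu and Zhou so that they preserve the crystal lattice. They then permute the crystal by a one-periodic version of Park's operators on extended crystals \cite{Pa22}, and a bar involution singles out the top degree component. In quasi-split finite type, the ibraid group is known to preserve a dual canonical basis of $\tUi$ \cite{CLPRW26}. Our argument needs no such basis. The rigidity of $H$ is an observation of Ishii and Uehara \cite{IU05}.

For a general diagram we let $q\to1$ in the star product model. We then restrict to a split subalgebra with the same relative Weyl group, in the manner of Borel and Tits \cite{BT65}. It follows that a braid acting trivially on $\Ui$ fixes every $S_j$ up to shift.

It remains to identify these braids, which is done in Theorem~\ref{thm:stabilizer} and its corollary. That theorem is the counterpart, for folded preprojective algebras, of the stabilizer theorem of \cite{OAI26b}. The strategy of its proof (a frame, harmonic heights and the lowering of paths) is due to \cite{OAI26a,OAI26b}. Since the category that models the crystal differs from theirs, we give a complete proof. It is short because we only keep track of the highest cohomology.

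Section~\ref{sec:prelim} fixes notation and states the results of \cite{LZ26} that we use. Section~\ref{sec:category} treats the categorical action, and Section~\ref{sec:split} proves Theorem~\ref{thm:C}. The reduction to split type occupies Section~\ref{sec:classical}. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in Section~\ref{sec:faithful}.

%%%%%%%%%%%%%%%%%%%%
\section{Quantum groups, iquantum groups and the Letzter map}\label{sec:prelim}

This section collects the background, in the conventions of \cite{LZ26}.

\subsection{Quantum groups}
Let $(a_{ij})_{i,j\in\I}$ be a symmetrizable generalized Cartan matrix with Weyl group $W$ and form $(\alpha_i,\alpha_j)=\epsilon_ia_{ij}$. Let $\K$ be the algebraic closure of $\Q(q)$, and put $q_i=q^{\epsilon_i}$. The Drinfeld double $\tU$ has generators $E_i,F_i,K_i^{\pm1},K_i'^{\pm1}$, and $\U=\tU/(K_iK_i'-1)$. The bar involution of $\U$ and the anti-involution $\sigma$ both fix $E_i,F_i$ and invert $K_i$. The skew derivations of $\U^-$ are defined by
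\[
[E_i,y]=\frac{K_i\partial_i^L(y)-\partial_i^R(y)K_i^{-1}}{q_i-q_i^{-1}}.
\]

We write $T_i=T''_{i,+1}$ for Lusztig's automorphism of $\U$, and $\widetilde T_i$ for its lift to $\tU$. Thus $T_i^{-1}=T'_{i,-1}$, and
\[
T_i^{-1}(F_i)=-E_iK_i,\qquad T_i^{-1}(F_j)=\sum_{r+s=-a_{ij}}(-q_i)^rF_i^{(s)}F_jF_i^{(r)}\quad(j\ne i).
\]
If $I\subseteq\I$ is of finite type, with longest element $w_I$, and $w_I\alpha_k=-\alpha_{k'}$ for $k\in I$, then
\begin{equation}\label{eq:longest}
T_{w_I}(E_k)=-F_{k'}K_{k'},\qquad T_{w_I}(F_k)=-K_{k'}^{-1}E_{k'}.
\end{equation}
The positive lift of a Coxeter group element $w$ to the braid group is denoted by $\dot w$.

\subsection{$\mathrm i$Quantum groups}
Let $(\I=\wI\sqcup\bI,\tau)$ be admissible. This means that $\bI$ is of finite type, that its longest element $\bw$ acts as $-\tau$ on its simple roots, and that $\alpha_j(2\rho_\bullet^\vee)$ is even when $j=\tau j\in\wI$. Here $2\rho_\bullet^\vee$ is the sum of the positive coroots of $\bI$. Put $\theta=-\bw\tau$.

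Fix representatives $\wItau$ for the $\tau$-orbits in $\wI$. Let $\fI$ consist of those $i\in\wItau$ for which $\bIi=\bI\cup\{i,\tau i\}$ is of finite type. For such $i$, the longest element $\bwi$ acts on the simple roots of $\bIi$ as $-\tau_i$, where $\tau_i$ is a diagram involution preserving $\bI$. The elements $\br_i=\bwi\bw$ commute with $\theta$ and are Coxeter generators of $W^\circ$.

The algebra $\tUi$ is generated by the Drinfeld double of $\bI$ and by
\[
B_i=F_i+\widetilde T_{\bw}(E_{\tau i})K_i',\qquad \widetilde k_i^{\pm1}=(K_iK'_{\tau i})^{\pm1}\qquad(i\in\wI).
\]
The distinguished parameter is $\vs_i=-q^{-(\alpha_i,\alpha_i-\theta\alpha_i)/2}$ for $i\in\wI$, and $\vs_i=1$ for $i\in\bI$. Choose $\tau$-invariant square roots, equal to $1$ on $\bI$. Let $\widetilde\Psi$ be the automorphism fixing $F_i$ and multiplying $E_i,K_i,K_i'$ by $\vs_i^{1/2}$, and put $\tT_w=\widetilde\Psi^{-1}\widetilde T_w\widetilde\Psi$.

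Let $\pi:\tU\to\U$ be $\widetilde\Psi$ followed by the quotient map. Then $\pi\tT_w=T_w\pi$. We set $\Ui=\pi(\tUi)$, and write $B_i$ also for $\pi(B_i)=F_i+\vs_iT_{\bw}(E_{\tau i})K_i^{-1}$.

\subsection{Letzter map}
Let $\U_\bullet$ be the quantum group of $\bI$. Let $\cH_\bullet$ be generated by $\U_\bullet$ and the $K_iK_{\tau i}^{-1}$, and put $\cA=\cH_\bullet\U^-$. Consider the algebra generated by $\cA$ and the elements $E_iK_i^{-1},K_i^{-1}$, $i\in\wI$. It is the direct sum of $\cA$ and the left ideal generated by the spaces $E_iK_i^{-1}\cH_\bullet$ and $K_i^{-1}\cH_\bullet$. Let $\psi$ be the projection onto $\cA$.

By \cite{KY21,KY26}, $\psi$ restricts to an isomorphism of $\cH_\bullet$-bimodules $\Ui\to\cA$. It sends $B_i$ to $F_i$, commutes with $T_{\bw}$, and satisfies $\psi(ab)=\psi(a\psi(b))$. Give $B_i$ and $F_i$ degree one for $i\in\wI$, and $\cH_\bullet$ degree zero. Then $\psi$ is filtered and $\gr\psi$ is an algebra isomorphism. The map $\sigma^\imath=\psi^{-1}\sigma\psi$ is an anti-involution of $\Ui$. The multiplication transported to $\cA$ by $\psi$ is the star product. The same construction applies to $\tUi$, with $\widetilde\cH_\bullet$ generated by the Drinfeld double of $\bI$ and the $\widetilde k_i^{\pm1}$, and $\psi\pi=\pi\psi$.

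For $i\in\fI$, let $\U_{\bullet,i}$ be the quantum group of $\bIi$, and put
\[
\cR_i'=\U_{\bullet,i}^-\cap T_{\bw}^{-1}(\U_{\bullet,i}^-),\qquad \cR_{\bullet,i}=\U^-\cap T_{\bwi}(\U^-).
\]
The algebra $\cR_i'$ is generated by iterated $q$-commutators of $F_i$ and $F_{\tau i}$ with the $F_k$, $k\in\bI$. The algebra $\cR_{\bullet,i}$ is generated by iterated $q$-commutators of the $F_j$, $j\notin\bIi$, with the $F_k$, $k\in\bIi$. Multiplication gives $\cA\cong\cH_\bullet\otimes\cR_i'\otimes\cR_{\bullet,i}$.

\begin{theorem}[{\cite[\S3.4, \S5.3, \S6.3]{LZ26}}]\label{thm:LZ}
Let $\widetilde\Upsilon_i$ be the quasi $K$-matrix of $\bIi$, for $i\in\fI$.
\begin{enumerate}
\item The maps $\tTT_i:x\mapsto\widetilde\Upsilon_i\tT_{\br_i}^{-1}(x)\widetilde\Upsilon_i^{-1}$ are automorphisms of $\tUi$. They commute with $\widetilde T_{\bw}$ and satisfy $\tTT_i^{-1}=\sigma^\imath\tTT_i\sigma^\imath$. Sending $\dot\br_i$ to $\tTT_i$ defines a homomorphism \eqref{eq:action}.
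\item If $w\in W^\circ$ and $w\alpha_j=\alpha_k$ with $j,k\in\wI$, then $\tTT_{\dot w}(B_j)=B_k$.
\item Let $h\in\widetilde\cH_\bullet$, $u\in(\cR_i')_{-\mu}$ and $x\in(\cR_{\bullet,i})_{-\nu}$. Put $\mu'=\tau_i\tau\mu$ and $\vs_\mu=\prod_k\vs_k^{\mu_k}$. Then
\[
\psi\tTT_i\psi^{-1}(hux)=\vs_\mu q^{(\mu,\mu+\theta\mu+2\nu)/2}\,\tT_{\br_i}^{-1}(hx)\,\tT_{\bw}^2(\tau_i\tau u)\,(K_{\mu'}K'_{-\theta\mu'})^{-1}.
\]
\end{enumerate}
\end{theorem}

Our $\tTT_i$ is $\tTT'_{i,-1}$ in \cite{LZ26}. Using its inverse $\tTT''_{i,+1}$ instead does not affect Theorem~\ref{thm:A}. By (1), $\tTT_\beta$ descends to an automorphism $\TT_\beta$ of $\Ui$. Put $\Phi_\beta=\psi\TT_\beta\psi^{-1}$. Applying $\pi$, we get $\Phi_i^{-1}=\sigma\Phi_i\sigma$ and, for $h\in\cH_\bullet$,
\begin{equation}\label{eq:Phi}
\Phi_i(hux)=q^{(\mu,\mu+\theta\mu+2\nu)/2}\,T_{\br_i}^{-1}(hx)\,T_{\bw}^2(\tau_i\tau u)\,K_{\mu'+\theta\mu'}^{-1}.
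\end{equation}

%%%%%%%%%%%%%%%%%%%%
\section{Braid group symmetries of preprojective algebras}\label{sec:category}

Here we find the braids that fix all simple modules up to shift, following the strategy of \cite{OAI26a,OAI26b}.

Let $C=(c_{ij})_{i,j\in\J}$ be a nonempty symmetrizable generalized Cartan matrix. For $J\subseteq\J$, the braid group $\Br_J$ of $W_J$ embeds in $\Br_\J$ \cite{vdL83}. Let $\Br_J^+$ be its positive monoid. If $J$ is of finite type, put $\Delta_J=\dot w_J$. In that case $\Br_J=(\Br_J^+)^{-1}\Br_J^+$, least common right multiples exist in $\Br_J^+$, and that of $\dot s_i,\dot s_j$ is $\Delta_{\{i,j\}}$ \cite{BS72}.

\subsection{The framed category}
By \cite[14.1.2]{Lus93}, $C$ is obtained by folding a finite graph $\Gamma$ along an automorphism $a$. The $a$-orbits of vertices are indexed by $\J$, and no edge joins two vertices of one orbit. We enlarge $\Gamma$ in two ways. To each vertex we attach a new pendant vertex, and we denote by $j'$ the pendant orbit attached to $j$. We also add a vertex $o$, joined by two edges to each vertex of $\Gamma$. The new graph is connected and not Dynkin, and $a$ extends to it.

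Let $\Pi$ be its completed preprojective algebra over $\mathbb C$, formed with an $a$-invariant orientation. A \emph{module} is a finite-dimensional $\Pi$-module. Let $\cD$ be the derived category of complexes with finite-dimensional total cohomology. Let $\cD_J$ consist of the objects whose cohomology is supported on $J$. We write $\hom^m$ and $\ext^m$ for the dimensions of $\Hom^m$ and $\Ext^m$.

Let $S_j,S_j',S_o$ be the sums of the simple modules over the orbits $j,j',o$, with dimension vectors $\alpha_j,\alpha_j',\alpha_o$. For the symmetric Cartan form of the graph we have $(\alpha_i,\alpha_j)=|i|c_{ij}$, where $|i|$ is the size of the orbit. Let $\soc_jM$ and $\hd_jM$ be the parts of the socle and the top of $M$ supported on $j$. We use the following facts from \cite{CB00}, \cite[\S III.1]{BIRS09} and \cite[\S5]{BKT14}.

\begin{enumerate}
\item[(D1)] The category $\cD$ is $2$-Calabi--Yau. For modules $M,N$,
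\[
\hom(M,N)-\ext^1(M,N)+\ext^2(M,N)=(\dv M,\dv N).
\]
\item[(D2)] The twists $\Pi(1-e_p)\Pi\otimes^{\mathbf L}_\Pi-$ at the vertices $p$ are autoequivalences satisfying the braid relations. So $\Br_\J$ acts on isomorphism classes, with $\dot s_i$ acting as the product of the twists over the orbit $i$. This lifts the action of $W_\J$ on the Grothendieck group. We have $\dot s_iS_i\cong S_i[1]$, and $\dot s_iS_j'\cong S_j'$ for $j\neq i$. For $g\in\Br_J$, the vectors $\dv H^m(gX)$ and $\dv H^m(X)$ agree outside $J$.
\item[(D3)] For $w\in W_\J$, the functor $\dot w$ sends modules into $\cD^{[-1,0]}$, and its inverse sends them into $\cD^{[0,1]}$. For a module $M$,
\[
H^{-1}(\dot s_iM)\cong\soc_iM,\qquad \hd_iH^0(\dot s_iM)=0,\qquad H^1(\dot s_i^{-1}M)\cong\hd_iM.
\]
\end{enumerate}

Call an object \emph{invariant} if its isomorphism class is fixed by $a$. Invariance is preserved by $\Br_\J$ and by taking cohomology. If $M$ is invariant and $\hd_jM\ne0$, then $S_j$ is a quotient of $M$.

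The spectral sequence
\begin{equation}\label{eq:spectral}
E_2^{p,m}=\bigoplus_n\Ext^p(H^nX,H^{n+m}Y)\Longrightarrow\Hom^{p+m}(X,Y)
\end{equation}
has only the columns $p=0,1,2$, so its middle column survives. Hence
\begin{equation}\label{eq:middle}
\hom^{m+1}(X,Y)\ge\sum_n\ext^1(H^nX,H^{n+m}Y).
\end{equation}
If $X$ and $Y$ have disjoint supports, the outer columns vanish and equality holds. In particular, for invariant $X$ supported on $\J\cup\{o\}$,
\begin{equation}\label{eq:test}
\hom^{1-m}(X,S_j')=|j|\,(\dv H^mX)_j,
\end{equation}
where the subscript denotes the coefficient of $\alpha_j$.

\begin{lemma}\label{lem:modules}
Let $J$ be of finite type.
\begin{enumerate}
\item If $\soc_jN=0$ for all $j\in J$, then $\dot wN$ is a module for every $w\in W_J$.
\item The functor $\Delta_J[-1]$ permutes the simple modules in $\cD_J$. Hence it preserves the standard $t$-structure of $\cD_J$.
\end{enumerate}
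\end{lemma}
\begin{proof}
(1) For $j\in J$ we have $\dot w^{-1}S_j[1]\in\cD_J^{\le0}$, so $\Hom(S_j[1],\dot wN)=0$. Since $H^{-1}(\dot wN)$ is supported on $J$, it vanishes.

(2) Let $S\in\cD_J$ be simple. Each $\dot s_j$, $j\in J$, left divides $\Delta_J$. So $H^0(\Delta_JS)$ has zero top by (D3), and vanishes. Thus $\Delta_JS[-1]$ is a module whose dimension vector is the simple root $-w_J\dv S$.
\end{proof}

The next lemma is a form of the method of Brav and Thomas \cite{BT11}.

\begin{lemma}\label{lem:detect}
Let $Z\subseteq J$ with $J$ of finite type. Let $E=\bigoplus_{j\in J\setminus Z}S_j'$ and $g\in\Br_J$.
\begin{enumerate}
\item If $\Hom(gE,\cD_J^{\ge0})=0$, then $g\in\Br_J^+\Br_Z$.
\item If $gE\cong E$, then $g\in\Br_Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cU=\{u\in\Br_J\mid\Hom(uE,\cD_J^{\ge0})=0\}$. Then $1\in\cU$, and $\Br_J^+\cU\subseteq\cU$ by (D3). We make two observations.

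First, if $\dot s_i^{-1}u$ and $\dot s_j^{-1}u$ lie in $\cU$, then so does $\Delta_{\{i,j\}}^{-1}u$. Indeed, $uE$ has no nonzero maps to $\cD_J^{\ge0}$, $S_i[1]$ or $S_j[1]$. For $V\in\cD_J^{\ge0}$, the object $\Delta_{\{i,j\}}V$ lies in $\cD_J^{\ge-1}$, and its $H^{-1}$ is supported on $\{i,j\}$. So $\Hom(uE,\Delta_{\{i,j\}}V)=0$.

Second, if $p\in\Br_J^+$ and $p^{-1}\in\cU$, then $p\in\Br_Z$. Otherwise $p=p'\dot s_jp''$ with $p'\in\Br_Z^+$, $j\notin Z$ and $p''\in\Br_J^+$. Then $\dot s_j^{-1}p'^{-1}=p''p^{-1}\in\cU$. But $\Hom(\dot s_j^{-1}p'^{-1}E,S_j)=\Ext^1(E,S_j)\ne0$.

Now let $g=p_1^{-1}p_2\in\cU$, with $p_1,p_2\in\Br_J^+$, and fix a common right multiple of $p_1$ and $p_2$. Let $R$ be the set of its left divisors $r$ with $r^{-1}p_2\in\cU$. This finite set contains $p_1,p_2$ and is closed under left divisors. By the first observation, $r\dot s_i,r\dot s_j\in R$ implies $r\Delta_{\{i,j\}}\in R$. By Newman's diamond lemma, $R$ contains an element $p_1r_1=p_2r_2$ with $r_1,r_2\in\Br_J^+$. Then $g=r_1r_2^{-1}$ and $r_2^{-1}\in\cU$, so $r_2\in\Br_Z$. This proves (1).

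If $gE\cong E$, then $g\in\cU$ and $r_1E\cong E$. So $r_1^{-1}\in\cU$, and $r_1\in\Br_Z$. This proves (2).
\end{proof}

\subsection{Harmonic heights}
A \emph{coset} is a pair $v=(J,\Br_Jg)$, where $g\in\Br_\J$ and $J$ is of finite type. We call $J$ its type. Cosets are ordered by inclusion in both entries. A path is a sequence in which consecutive cosets are comparable. Any two cosets are joined by a path, since the $\dot s_i$ generate $\Br_\J$.

The inverse of a Cartan matrix of finite type has nonnegative entries. So for $J$ of finite type and $y$ in the span of $\alpha_o$ and the $\alpha_j$, $j\in\J$,
\begin{equation}\label{eq:max}
y\ge0\text{ outside }J\quad\text{and}\quad(y,\alpha_j)\ge0\text{ for }j\in J\qquad\Longrightarrow\qquad y\ge0.
\end{equation}

Let $x^m(v)$ be the unique vector that agrees with $\dv H^m(gS_o)$ outside $J$ and is orthogonal to all $\alpha_j$, $j\in J$. It depends only on $v$, by (D2), and it is nonnegative. Let $l(v)$ be the largest $m$ with $x^m(v)\ne0$. Since $x^0(v)_o=1$, we have $l(v)\ge0$. Put $x(v)=x^{l(v)}(v)$.

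Fix a real linear form $\|\cdot\|$ whose coefficients are positive and linearly independent over $\Q$. The \emph{height} of $v$ is
\[
h(v)=\bigl(l(v),\|x(v)\|\bigr),
\]
ordered lexicographically. It determines $x(v)$. The vectors $x(v)$ have bounded denominators, so the set of heights is well ordered. Put
\[
P(v)=\{j\in\J\mid(x(v),\alpha_j)>0\},\qquad \Lk(v)=\{v'\le v\mid h(v')<h(v)\}.
\]
For $J'\supseteq J$ of finite type, let $v^{J'}=(J',\Br_{J'}g)$.

\begin{lemma}\label{lem:up}
Let $v$ have type $J$. Then $J\cup P(v)$ is of finite type. If $J\subsetneq J'\subseteq J\cup P(v)$, then $h(v^{J'})<h(v)$. If $J'\cap P(v)=\emptyset$, then $h(v^{J'})\ge h(v)$.
\end{lemma}
\begin{proof}
Let $G$ be a connected component of $J\cup P(v)$ meeting $P(v)$, and let $y\geq 0$ be the restriction of $x(v)$ to $G$. Then $(y,\alpha_j)\ge(x(v),\alpha_j)\ge0$ for $j\in G$, and one of these numbers is positive. So $G$ is of finite type by \cite[Theorem 4.3]{Kac90}.

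We have $l(v^{J'})\le l(v)$. The other two assertions follow by applying \eqref{eq:max}, for $J'$, to $\pm\bigl(x(v)-x^{l(v)}(v^{J'})\bigr)$.
\end{proof}

\begin{lemma}\label{lem:top}
A coset $v$ of type $J$ has a representative $g$ such that $gS_o\in\cD^{\le l(v)}$ and $\hd_jH^{l(v)}(gS_o)\ne0$ for all $j\in J$.
\end{lemma}
\begin{proof}
Put $l=l(v)$. If the highest cohomology of $gS_o$ lies in a degree above $l$, it is supported on $J$. Replacing $g$ by $\Delta_Jg$ then lowers that degree, by (D3) and Lemma~\ref{lem:modules}(2). So we may assume $gS_o\in\cD^{\le l}$.

If $\hd_jH^l(gS_o)=0$ for some $j\in J$, then $\dot s_j^{-1}gS_o\in\cD^{\le l}$ as well. It therefore suffices to bound the length of those $p\in\Br_J^+$ for which $p^{-1}gS_o\in\cD^{\le l}$.

For such $p$ and for $V\in\cD_J^{\ge0}$, we have $\Hom^m(S_o,g^{-1}pV)=0$ whenever $m<-l$. The equality case of \eqref{eq:middle} gives $g^{-1}pV\in\cD^{\ge-l-1}$. Hence $pV\in\cD_J^{\ge-c}$, with $c$ depending only on $g$ and $l$, and so $\Delta_J^{-c}pV\in\cD_J^{\ge0}$. Lemma~\ref{lem:detect}(1), with $Z=\emptyset$, now gives $p^{-1}\Delta_J^c\in\Br_J^+$. This bounds the length of $p$.
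\end{proof}

The following estimate says that a local minimum of the height is a global one.

\begin{proposition}\label{prop:minimum}
Let $v=(I,\Br_Ig)$ satisfy $\Lk(v)=\emptyset$, and put $x=x(v)$. Let $J\supseteq I$ be any subset of $\J$ disjoint from $P(v)$. Suppose that $v'=(I',\Br_{I'}ug)$, with $I'\subseteq J$ and $u\in\Br_J$, satisfies $h(v')\le h(v)$. Then $h(v')=h(v)$, and $uS_j'\cong S_j'$ for all $j\in J$ with $(x,\alpha_j)<0$.
\end{proposition}
\begin{proof}
The group $\Br_I$ fixes $S_j'$ for $j\notin I$. So we may change $g$ within its coset, and we may replace $v$ by a smaller coset of the same height. Thus we assume that every coset strictly contained in $v$ is strictly higher than $v$, and that $g$ is as in Lemma~\ref{lem:top}. Put $l=l(v)$, $X=gS_o[l]\in\cD^{\le0}$ and $M=H^0X$.

\emph{Step 1.} We claim that every invariant module $N$ with $\Hom(M,N)=0$ satisfies
\begin{equation}\label{eq:key}
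\ext^1(M,N)\ge-(x,\dv N),
\end{equation}
and that equality forces $(\dv N,\alpha_i)=0$ for all $i\in I$.

For $w\in W_I$ we have $\dot wX\in\cD^{\le0}$ and $H^0(\dot wX)=H^0(\dot wM)$. Write
\[
\dv H^0(\dot wM)=x+\sum_{i\in I}\xi_i(w)\alpha_i.
\]
Let $v''$ be the coset of type $I\setminus\{i\}$ through $\dot wg$. Then $l(v'')=l$ and $x(v'')=x+\xi_i(w)y$. Here $y$ agrees with $\alpha_i$ outside $I\setminus\{i\}$ and is orthogonal to the simple roots of $I\setminus\{i\}$, so $y\ge0$ by \eqref{eq:max}. Since $h(v'')>h(v)$, we get $\xi_i(w)>0$.

Every $S_i$, $i\in I$, is a quotient of $M$, so $\soc_iN=0$. Choose $w\in W_I$ with $(w\dv N,\alpha_i)\le0$ for all $i\in I$. By Lemma~\ref{lem:modules}(1), $\dot wN$ is a module. Using \eqref{eq:middle}, (D1) and $wx=x$, we find
\begin{align*}
\ext^1(M,N)=\hom^1(\dot wM,\dot wN)&\ge\ext^1(H^0(\dot wM),\dot wN)\\
&\ge-(x,\dv N)-\sum_{i\in I}\xi_i(w)(\alpha_i,w\dv N).
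\end{align*}
The claim follows.

Suppose in addition that $N$ is supported on $J$ and $\Ext^1(M,N)=0$. Then $(x,\dv N)\le0$, so both sides of \eqref{eq:key} are zero. Hence $(\dv M,\dv N)=0$, and (D1) gives $\Ext^\bullet(M,N)=0$.

\emph{Step 2.} Let $j\in J\setminus I'$, $Y=u^{-1}S_j'$ and $N_m=H^mY$. By (D2), $N_m$ is supported on $J$ for $m\ne0$. Also $\dv N_0=\alpha_j'+\gamma$, with $\gamma\ge0$ supported on $J$. Since $l(v')\le l$, formula \eqref{eq:test} gives
\[
\Hom^m(X,Y)=0\quad(m\le0),\qquad \hom^1(X,Y)=|j|\,x^l(v')_j.
\]

We show by increasing induction on $m\le0$ that $\Hom(M,N_m)=0$, and that $\Ext^\bullet(M,N_m)=0$ if $m<0$. The induction hypothesis gives $\Hom^\bullet(M,\tau_{<m}Y)=0$. So any map $M\to N_m$ lifts to $M\to(\tau_{\le m}Y)[m]$, and is induced on $H^0$ by a map $X\to Y[m]$. It is therefore zero. If $m<0$, then \eqref{eq:middle} gives $\Ext^1(M,N_m)=0$, and the end of Step 1 applies.

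We may now use \eqref{eq:key} for $N_0$. Together with \eqref{eq:middle}, it yields
\begin{equation}\label{eq:bound}
|j|\,x^l(v')_j\ge\ext^1(M,N_0)\ge|j|\,x_j-(x,\gamma)\ge|j|\,x_j.
\end{equation}

\emph{Step 3.} The vector $x^l(v')-x$ vanishes outside $J$, and is nonnegative on $J\setminus I'$ by \eqref{eq:bound}. It pairs nonnegatively with $\alpha_i$ for $i\in I'$. By \eqref{eq:max}, $x^l(v')\ge x$. Since $h(v')\le h(v)$, we conclude that $x^l(v')=x$ and $h(v')=h(v)$.

Let $j\in J$ satisfy $(x,\alpha_j)<0$. Then $j\notin I'$, and equality in \eqref{eq:bound} gives $\gamma_j=0$. The orbit $j'$ is adjacent only to $j$, so $S_j'$ is a direct summand of $N_0$. For $m\ne0$, the groups $\Ext^p(S_j',N_m)$ and $\Ext^p(N_m,S_j')$ vanish for $p\neq1$. Hence the inclusion $S_j'\to N_0$ and the projection $N_0\to S_j'$ are induced by maps to and from $Y$. Thus $S_j'$ is a direct summand of $Y$. As $\End Y\cong\End S_j'$, we get $Y\cong S_j'$.
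\end{proof}

\begin{corollary}\label{cor:link}
For every coset $v$, the set $\Lk(v)$ is empty or connected.
\end{corollary}
\begin{proof}
Let $J$ be the type of $v$. In each of two components of $\Lk(v)$ choose a coset of least height. Call these $v_1,v_2$, with $h(v_2)\le h(v_1)$, and choose representatives $g_1,g_2$. Minimality gives $\Lk(v_1)=\emptyset$. By Lemma~\ref{lem:up}, it also gives $J\cap P(v_1)=\emptyset$.

Put $Z=\{j\in J\mid(x(v_1),\alpha_j)=0\}$. By Proposition~\ref{prop:minimum}, $x(v_2)=x(v_1)$, and $g_2g_1^{-1}$ fixes $S_j'$ for $j\in J\setminus Z$. So $g_2g_1^{-1}\in\Br_Z$ by Lemma~\ref{lem:detect}(2). The coset $v_1^Z\le v$ contains $v_1$ and $v_2$, and has the same height as they do. The two components therefore coincide.
\end{proof}

\subsection{The stabilizer of the frame}

\begin{theorem}[{cf.\ \cite{OAI26b}}]\label{thm:stabilizer}
If $g\in\Br_\J$ and $gS_o\cong S_o$, then $g=1$.
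\end{theorem}
\begin{proof}
The cosets $(\emptyset,\{1\})$ and $(\emptyset,\{g\})$ have height $h_0=(0,\|\alpha_o\|)$. Join them by a path whose greatest height $c$ is as small as possible. A coset of height at most $h_0$ has $x(v)=\alpha_o$, and hence has empty type. So if $c=h_0$, the path is constant and $g=1$.

Suppose $c>h_0$. Let $v_1,\dots,v_r$ be a maximal run of cosets of height $c$ in the path, with lower neighbors $v_0$ and $v_{r+1}$. Let $J_t$ be the type of $v_t$. The set $P=P(v_t)$ is the same for $1\le t\le r$. We join $v_0$ to $v_{r+1}$ below height $c$. Doing so for every run contradicts the choice of $c$.

Assume $P\ne\emptyset$. By Lemma~\ref{lem:up}, the cosets $v_t^{J_t\cup P}$, $1\le t\le r$, form a path below height $c$. If $v_0\le v_1$, then $v_0\le v_1^{J_1\cup P}$. If $v_0\ge v_1$, then $J_0$ meets $P$ by the same lemma. In that case $v_1^{J_0\cap(J_1\cup P)}$ has height less than $c$, and is contained in both $v_0$ and $v_1^{J_1\cup P}$. The other end is treated in the same way.

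Assume $P=\emptyset$. Lemma~\ref{lem:up} shows that $v_0\in\Lk(v_1)$ and $v_{r+1}\in\Lk(v_r)$. Since $h(v_0)<c$, Proposition~\ref{prop:minimum} with $J=\J$ shows that $\Lk(v_t)\ne\emptyset$ for $1\le t\le r$. These sets are connected by Corollary~\ref{cor:link}, and of any two consecutive ones, one contains the other. So their union is connected.
\end{proof}

\begin{corollary}\label{cor:shifts}
Let $C$ be indecomposable, and let $\beta\in\Br_\J$ satisfy $\beta S_j\cong S_j[n_j]$ for all $j\in\J$. Then $\beta=1$, or $C$ is of finite type and $\beta$ is a power of $\Delta_\J$.
\end{corollary}
\begin{proof}
For adjacent $i,j$, the space $\Hom^\bullet(S_i,S_j)$ is nonzero and lies in degree one. So all $n_j$ equal one integer $n$.

Suppose $n\ne0$. Then $\Hom^1(\beta S_o,S_j)=0$ for all $j$. By \eqref{eq:middle} and (D1), $(\dv H^0(\beta S_o),\alpha_j)\ge0$. The nonnegative vector $\dv H^0(\beta S_o)-\alpha_o$ thus pairs positively with every $\alpha_j$, so $C$ is of finite type. We then replace $\beta$ by $\Delta_\J^{-n}\beta$. By Lemma~\ref{lem:modules}(2), it remains to show that a braid $\beta$ permuting the $S_j$ is trivial.

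Put $X=\beta S_o$. Then $\Hom^\bullet(X,S_j)$ and $\Hom^\bullet(S_j,X)$ lie in degree one for all $j$. Looking at the extreme cohomology of $X$, we see that $X$ is a module with $\soc_jX=\hd_jX=0$ for all $j\in\J$. So $S_o\subseteq X$. The quotient $X/S_o$ is supported on $\J$, and must be zero. Now Theorem~\ref{thm:stabilizer} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{$\mathrm i$Braid group symmetries via crystals}\label{sec:split}

Throughout this section, $\Ui$ is the iquantum group of the split diagram with Cartan matrix $C$. We work over $\mathbb F=\Q(\sqrt{-1},q^{1/2})$, on which the bar involution inverts $q^{1/2}$ and $\sqrt{-1}$. Here $\cA=\U^-$ and $\cR_{\bullet,i}=\ker\partial_i^R$. Formula \eqref{eq:Phi} becomes
\begin{equation}\label{eq:Phi-split}
\Phi_i(F_i^{(n)}x)=q^{n(\alpha_i,\nu)}T_i^{-1}(x)F_i^{(n)},\qquad x\in(\ker\partial_i^R)_{-\nu}.
\end{equation}

\subsection{An action on the crystal}
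Equip $\U^-$ with Lusztig's form, normalized by $(F_j,F_j)=(1-q_j^{-2})^{-1}$. Let $\bB$ be the canonical basis, $\{b^*\}$ the dual basis, and $\cL=\Z[q^{-1}]\bB$. The crystal data $\varepsilon_i,\tilde e_i,\tilde f_i$ refer to left multiplication by $F_i$, and the starred data to right multiplication.

The automorphism $T'_{i,+1}:x\mapsto\ov{T_i^{-1}(\ov x)}$ restricts to an isometry from $\ker\partial_i^L$ onto $\ker\partial_i^R$ \cite[38.2.1]{Lus93}. By \cite{Sa94,Lus96}, it matches the intersections of these spaces with $\cL$. Modulo $q^{-1}\cL$, it induces Saito's bijection
\[
\Lambda_i:\{b\mid\varepsilon_i(b)=0\}\longrightarrow\{b\mid\varepsilon_i^*(b)=0\},\qquad \Lambda_i(b)=\tilde f_i^{\varphi_i^*(b)}(\tilde e_i^*)^{\max}b.
\]
Define a linear automorphism $\Sigma_i$ of $\U^-$ and a permutation $\mathsf s_i$ of $\bB$ by
\[
\Sigma_i(F_i^{(n)}x)=T'_{i,+1}(x)F_i^{(n)}\quad(x\in\ker\partial_i^L),\qquad
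\mathsf s_i(b)=(\tilde f_i^*)^{\varepsilon_i(b)}\Lambda_i(\tilde e_i^{\max}b).
\]
Let $D$ be the antilinear bijection given by $D(y)=q^{-(\lambda,\lambda)/4}\,\ov y$ for $y\in\U^-_{-\lambda}$.

\begin{lemma}\label{lem:Sigma}
We have $\Phi_i=D\Sigma_iD^{-1}$. The operator $\Sigma_i$ is an isometry, $\Sigma_i\cL=\cL$, and $\Sigma_ib\equiv\mathsf s_i(b)$ modulo $q^{-1}\cL$ for $b\in\bB$.
\end{lemma}
\begin{proof}
The bar involution exchanges $\ker\partial_i^L$ and $\ker\partial_i^R$. For $\lambda=n\alpha_i+\nu$ and $\lambda'=n\alpha_i+s_i\nu$, we have $(\lambda,\lambda)-(\lambda',\lambda')=4n(\alpha_i,\nu)$. So the first assertion is a restatement of \eqref{eq:Phi-split}.

The decompositions
\[
\U^-=\bigoplus_nF_i^{(n)}\ker\partial_i^L=\bigoplus_n(\ker\partial_i^R)F_i^{(n)}
\]
are orthogonal. In both, multiplication by $F_i^{(n)}$ scales the form by $(F_i^{(n)},F_i^{(n)})$. They also hold for $\cL$, with the kernels intersected with $\cL$, and they define the two families of crystal operators. The remaining assertions now follow from the properties of $T'_{i,+1}$ recalled above.
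\end{proof}

We thus have actions $\beta\mapsto\Sigma_\beta$ and $\beta\mapsto\mathsf s_\beta$ of $\Br_\J$.

\subsection{A bar involution}

\begin{lemma}\label{lem:flat}
There is an antilinear anti-automorphism $\flat$ of $\Ui$ with $\flat(B_j)=-q_jB_j$ for all $j$. It commutes with every $\TT_i$.
\end{lemma}
\begin{proof}
Up to a rescaling automorphism of $\U$, the elements $\sqrt{-1}\,q_j^{1/2}B_j$ are the generators $F_j+q_j^{-1}E_jK_j^{-1}$. By \cite{CLW21}, an antilinear automorphism fixes all of them. Its composite with $\sigma^\imath$ is $\flat$.

From $\psi(ab)=\psi(a\psi(b))$ and the definition of $\partial_i^L$, we obtain the first of the star product formulas
\[
\psi\bigl(B_i\psi^{-1}(y)\bigr)=F_iy-\frac{\partial_i^L(y)}{q_i-q_i^{-1}},\qquad
\psi\bigl(\psi^{-1}(y)B_i\bigr)=yF_i-\frac{\partial_i^R(y)}{q_i-q_i^{-1}}.
\]
The second follows by applying $\sigma$.

Let $j\ne i$ and $c=c_{ij}$. Define $y_{-1}=0$, $y_0=F_j$ and
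\[
[m+1]_i\,y_{m+1}=F_iy_m-q_i^{-c-2m}y_mF_i\qquad(m\geq0).
\]
Induction gives $\partial_i^L(y_m)=0$ and $\partial_i^R(y_m)=(q_i-q_i^{-1})[c+m-1]_i\,y_{m-1}$. Also $y_{-c}=T_i^{-1}(F_j)$. The elements $b_m=\psi^{-1}(y_m)$ therefore satisfy
\[
[m+1]_i\,b_{m+1}=B_ib_m-q_i^{-c-2m}\bigl(b_mB_i+[c+m-1]_i\,b_{m-1}\bigr).
\]
A second induction gives $\flat(b_m)=-q_jq_i^{m(c+m)}b_m$. By \eqref{eq:Phi-split}, $\TT_i(B_j)=b_{-c}$ and $\TT_i(B_i)=B_i$. So $\flat\TT_i$ and $\TT_i\flat$ agree on the generators.
\end{proof}

\begin{proposition}\label{prop:leading}
Let $\beta\in\Br_\J$, $j\in\J$ and $b=\mathsf s_\beta(F_j)$. The top degree component of $\Sigma_\beta(F_j^*)$ is $b^*$. In particular, the coefficient of $F_j$ in $\Sigma_\beta^{-1}(b)$ is $1$.
\end{proposition}
\begin{proof}
Write $z=\Sigma_\beta(F_j^*)=\sum_{b'\in\bB}m(b')\,b'^*$. Since $\Sigma_\beta$ is an isometry, $m(b')=(F_j^*,\Sigma_\beta^{-1}b')$. This is the coefficient of $F_j$ in $\Sigma_\beta^{-1}(b')$. By Lemma~\ref{lem:Sigma},
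\begin{equation}\label{eq:m}
m(b')\in\delta_{b,b'}+q^{-1}\Z[q^{-1}].
\end{equation}

Let $y\mapsto y^\vee$ be the antilinear map fixing the dual canonical basis. By \cite[\S1.2]{Lus93} and the definition of $\flat$, for $y\in\U^-_{-\lambda}$ we have
\[
y^\vee=q^{-(\lambda,\lambda)/2}\prod_k(-q_k)^{-\lambda_k}\,\sigma(\ov y),\qquad
(\gr\flat)(y)=\prod_k(-q_k)^{\lambda_k}\,\sigma(\ov y).
\]
Hence $D(y^\vee)=(\gr\flat)(Dy)$.

The element $\psi^{-1}D(F_j^*)$ is a multiple of $B_j$, so this identity shows that it is fixed by $\flat$. By Lemmas~\ref{lem:Sigma} and~\ref{lem:flat}, its image $\psi^{-1}D(z)$ under $\TT_\beta$ is also fixed by $\flat$. So the top degree component of $z$ is fixed by $\vee$. For $b'$ of that degree, $m(b')$ is thus bar invariant, and \eqref{eq:m} gives $m(b')=\delta_{b,b'}$. The top degree component is nonzero, so it equals $b^*$.
\end{proof}

\subsection{The leading term}
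We recall two descriptions of the crystal.

By \cite[14.4.9]{Lus93}, $\bB$ is in weight-preserving bijection with the $a$-fixed part of the crystal $B_\Gamma(\infty)$ of $\Gamma$. Under this bijection, $\varepsilon_i=\varepsilon_p$ and $\varepsilon_i^*=\varepsilon_p^*$ for $p\in i$. The operators $\tilde f_i$ and $\tilde f_i^*$ become the products of the $\tilde f_p$ and of the $\tilde f_p^*$ over $p\in i$. Operators at distinct nonadjacent vertices commute, so $\mathsf s_i$ becomes $\prod_{p\in i}\mathsf s_p$.

By \cite{KS97}, $B_\Gamma(\infty)$ is the set of irreducible components of the varieties of modules supported on $\Gamma$. Let $M$ be a general point of a component $b$. Then $\varepsilon_p(b)=\dim\soc_pM$ and $\varepsilon_p^*(b)=\dim\hd_pM$. The modules $M/\soc_pM$ and $\ker(M\to\hd_pM)$ are general points of $\tilde e_p^{\max}b$ and $(\tilde e_p^*)^{\max}b$. If $\varepsilon_p(b)=0$, the twist $\dot s_pM$ is a general point of $\Lambda_p(b)$; see \cite[\S5]{BK12} and \cite[\S5]{BKT14}.

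A module $H$ is \emph{rigid} if $\Ext^1(H,H)=0$. Its orbit is then dense in a component, which we denote by $b(H)$. Put $H^\bullet X=\bigoplus_mH^mX$.

\begin{theorem}\label{thm:leading}
Let $\beta\in\Br_\J$ and $j\in\J$. The module $H=H^\bullet(\beta S_j)$ is rigid, and $b(H)=\mathsf s_\beta(F_j)$. The top degree component of $\psi(\TT_\beta(B_j))$ is a nonzero multiple of $\sigma(b(H)^*)$.
\end{theorem}
\begin{proof}
Let $X$ be the image of $S_j$ under any autoequivalence. We first show that $H^\bullet X$ is rigid, as in \cite{IU05}. The space $\Hom^\bullet(X,X)$ lies in degrees $0$ and $2$. So $E_2^{1,m}=0$ for $m\ne\pm1$ in \eqref{eq:spectral}, with $Y=X$. The space $\End X$ is spanned by the projections onto the indecomposable summands of $X$, so it embeds in $E_2^{0,0}$. Hence $E_2^{1,-1}=0$. By (D1), $E_2^{1,1}$ is dual to it and vanishes too.

Next we show that $b(H^\bullet(\dot s_pX))=\mathsf s_p\,b(H^\bullet X)$ for each vertex $p$ of $\Gamma$, when $X$ is supported on $\Gamma$. Put $M=H^\bullet X$ and $M'=H^\bullet(\dot s_pX)$. By (D3), for the single vertex $p$, there are exact sequences
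\[
0\to H^0(\dot s_pH^mX)\to H^m(\dot s_pX)\to H^{-1}(\dot s_pH^{m+1}X)\to0.
\]
Their sum is
\[
0\to\dot s_p(M/\soc_pM)\to M'\to\soc_pM\to0.
\]
The first term has no top at $p$, so the last term is $\hd_pM'$. Thus $\varepsilon_p^*(b(M'))=\varepsilon_p(b(M))$ and $(\tilde e_p^*)^{\max}b(M')=\Lambda_p(\tilde e_p^{\max}b(M))$, as required.

Applying this also to $\dot s_p^{-1}X$, and starting from $b(S_j)=F_j$, we get $b(H)=\mathsf s_\beta(F_j)$. The last assertion follows from Lemma~\ref{lem:Sigma} and Proposition~\ref{prop:leading}, since $D(b^*)$ is proportional to $\sigma(b^*)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Specialization and split subalgebras}\label{sec:classical}

We return to an arbitrary irreducible admissible diagram, with $\fI\ne\emptyset$. Our aim is to compare its symmetries at $q=1$ with those of a split diagram.

\subsection{Specialization at $q=1$}
Let $\fg$ be the derived Kac--Moody algebra over $\mathbb C$, with Chevalley generators $e_k,f_k$. Let $\bA$ be the localization of $\Q[q^{1/2}]$ at $q^{1/2}-1$. Let $\U_\bA$ be the $\bA$-subalgebra of $\U$ generated by the $E_k,F_k,K_k^{\pm1}$ and $(K_k-1)/(q_k-1)$. It has a triangular decomposition and a specialization map $\cl:\U_\bA\to U(\fg)$. This map identifies $\U_\bA^-/(q^{1/2}-1)$ with the rational form of $U(\mathfrak n^-)$; see \cite[\S\S3.3--3.4]{HK02}.

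Each $T_w$ preserves $\U_\bA$ and specializes to an automorphism $t_w$ of $\fg$, where
\begin{equation}\label{eq:Tits}
t_k^{-1}=\exp(\ad f_k)\exp(-\ad e_k)\exp(\ad f_k).
\end{equation}
Let $\omega$ be the involution $e_k\leftrightarrow-f_k$, which commutes with all $t_w$. Put $\vartheta=t_{\bw}\tau\omega$. This automorphism commutes with the $t_{\br_i}$ and maps $\fg_\lambda$ to $\fg_{\theta\lambda}$. Its square $t_{\bw}^2$ acts on $\fg_\lambda$ by $(-1)^{\lambda(2\rho_\bullet^\vee)}$ \cite[\S2]{Ko14}. Let $\fg_\bullet$ and $\fg_{\bullet,i}$ be the semisimple subalgebras attached to $\bI$ and $\bIi$. By \eqref{eq:longest},
\begin{equation}\label{eq:vartheta}
\vartheta=\id\ \text{ on }\fg_\bullet,\qquad t_{\br_i}^{-1}\vartheta=t_{\bw}^2\tau_i\tau\ \text{ on }\fg_{\bullet,i}.
\end{equation}

Put $\ov\lambda=(\lambda-\theta\lambda)/2$. Then $\ov\alpha_k=0$ for $k\in\bI$, and the $\ov\alpha_j=\ov\alpha_{\tau j}$, $j\in\wItau$, are linearly independent. On their span, $\br_i$ is the orthogonal reflection in $\ov\alpha_i$. The \emph{restricted grading} of $\fg$ is given by $\fg_{[\mu]}=\bigoplus_{\ov\lambda=\mu}\fg_\lambda$.

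Let $\fl=\fg_{[0]}$, and let $\fu$ be the sum of the components of negative degree. For $i\in\fI$, write $\fu=\fu_i\oplus\fu^i$. Here $\fu_i=\fu\cap\fg_{\bullet,i}$, and $\fu^i$ is the sum of the remaining components.

Consider automorphisms of $\fg$ that commute with $\vartheta$. Let $\cG$ be the group of those preserving each $\fg_{[\mu]}$. Let $\cG_i$ be the set of those mapping each $\fg_{[\mu]}$ to $\fg_{[\br_i\mu]}$. It contains $t_{\br_i}^{-1}$. Any $n\in\cG_i$ preserves $\fl$ and $\fu^i$, and $n\vartheta$ preserves $\fu_i$. So the PBW theorem gives a linear automorphism $\phi[n]$ of $U(\fl\oplus\fu)$, preserving $U(\fu)$, with
\[
\phi[n](hux)=n\bigl(hx\,\vartheta(u)\bigr),\qquad h\in U(\fl),\ u\in U(\fu_i),\ x\in U(\fu^i).
\]

\begin{lemma}\label{lem:special}
Suppose $\beta=\dot\br_{i_1}^{\eta_1}\cdots\dot\br_{i_r}^{\eta_r}$, with $\eta_s=\pm1$, acts trivially on $\Ui$. Then for any choice of $n_i\in\cG_i$, the operator $\phi[n_{i_1}]^{\eta_1}\cdots\phi[n_{i_r}]^{\eta_r}$ preserves the restricted grading of $U(\fu)$.
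\end{lemma}
\begin{proof}
Put $\cA_\bA=\cA\cap\U_\bA=(\cH_\bullet\cap\U_\bA)\U_\bA^-$. The iterated $q$-commutators generating $\cR_i'$ and $\cR_{\bullet,i}$ specialize to generators of the Lie algebras $\fu_i$ and $\fu^i$. Apply the PBW theorem and Nakayama's lemma in each weight space of $\U^-_\bA$. It follows that $\cA_\bA$ is spanned over $\bA$ by products $hux$, where $h\in\cH_\bullet\cap\U_\bA$ and $u,x$ are monomials in these commutators.

By \eqref{eq:Phi} and \eqref{eq:vartheta}, $\Phi_i$ preserves $\cA_\bA$, and $\cl\circ\Phi_i=\phi[t_{\br_i}^{-1}]\circ\cl$ on it. The inverse $\sigma\Phi_i\sigma$ also preserves $\cA_\bA$. So for $n_i=t_{\br_i}^{-1}$, the operator in the lemma is the identity on $U(\fu)$.

For $m,m'\in\cG$ and $n\in\cG_i$ we have $m\,\phi[n]\,m'=\phi[mnm']$ and $\cG_i=\cG n=n\cG$. So each $\phi[n]$ normalizes the image of $\cG$. Another choice of the $n_i$ therefore multiplies the operator by an element of $\cG$.
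\end{proof}

\subsection{A split subalgebra}

\begin{lemma}\label{lem:triple}
For $i\in\fI$ there are $\lambda_i\in\{\ov\alpha_i,2\ov\alpha_i\}$ and an $\mathfrak{sl}_2$-triple $(\mathsf e_i,\mathsf h_i,\mathsf f_i)$ in $\fg_{\bullet,i}$ with the following properties:
\begin{enumerate}
\item $\mathsf f_i\in\fg_{[-\lambda_i]}$, and $\vartheta$ exchanges $\mathsf e_i$ and $-\mathsf f_i$;
\item $\mathsf h_i$ acts on $\fg_{[\mu]}$ by $2(\lambda_i,\mu)/(\lambda_i,\lambda_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The automorphism $\vartheta^2$ acts on $\fg_{[m\ov\alpha_i]}$ by $(-1)^{m\alpha_i(2\rho_\bullet^\vee)}$. If $\alpha_i(2\rho_\bullet^\vee)$ is even, take $\lambda_i=\ov\alpha_i$. Otherwise $\tau i\ne i$ by admissibility, and $i$ is adjacent to a component of $\bI$. That component is $\tau$-stable, so it connects $i$ to $\tau i$. Then $\fg_{[2\ov\alpha_i]}\ne0$, and we take $\lambda_i=2\ov\alpha_i$.

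Let $\kappa$ be the Killing form of $\fg_{\bullet,i}$. Since $\vartheta^2=\id$ on $\fg_{[-\lambda_i]}$, the nondegenerate form $\kappa(\vartheta y,y')$ on this space is symmetric. Choose $\mathsf f_i$ with $\kappa(\vartheta\mathsf f_i,\mathsf f_i)\ne0$. Put $\mathsf e_i=-\vartheta\mathsf f_i$ and $\mathsf h_i=[\mathsf e_i,\mathsf f_i]$.

The element $\mathsf h_i$ lies in the $(-1)$-eigenspace of $\vartheta$ on $\fl\cap\fg_{\bullet,i}$. By \eqref{eq:vartheta}, this eigenspace is the line spanned by the Cartan element $h$ that acts on $\fg_{[\mu]}$ by $(\lambda_i,\mu)$. Moreover $\kappa(h,\mathsf h_i)=(\lambda_i,\lambda_i)\kappa(\mathsf e_i,\mathsf f_i)\ne0$. Rescaling $\mathsf f_i$ gives (2).
\end{proof}

Let $\J=\wItau$. For $j\in\J\setminus\fI$, put $\lambda_j=\ov\alpha_j$ and $\mathsf f_j=f_j$. Define a matrix $C$ by $c_{ii}=2$ and, for $i\ne j$,
\begin{equation}\label{eq:C}
c_{ij}=\begin{cases}2(\lambda_i,\lambda_j)/(\lambda_i,\lambda_i),&i\in\fI,\\ 8(\lambda_i,\lambda_j),&i\notin\fI.\end{cases}
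\end{equation}

\begin{lemma}\label{lem:C}
The matrix $C$ is an indecomposable symmetrizable generalized Cartan matrix, and
\begin{equation}\label{eq:Serre}
(\ad\mathsf f_i)^{1-c_{ij}}(\mathsf f_j)=0\qquad(i\in\fI,\ j\ne i).
\end{equation}
Sending $\dot\br_i$ to $\dot s_i$ identifies $\Br(W^\circ)$ with the subgroup $\Br_{\fI}$ of $\Br_\J$. If $C$ is of finite type, then so is $\I$.
\end{lemma}
\begin{proof}
Let $i\ne j$ in $\J$. We have $2(\ov\alpha_i,\ov\alpha_j)=(\alpha_i,\alpha_j+\bw\alpha_{\tau j})\in\Z_{\le0}$. The support of $\alpha_j+\bw\alpha_{\tau j}$ consists of $j$, $\tau j$ and the components of $\bI$ adjacent to them. The pairing is negative exactly when $i$ is adjacent to this support. So $C$ is indecomposable, and $c_{ij}\in4\Z_{\le0}$ for $i\notin\fI$.

For $i\in\fI$, the $\fg_{\bullet,i}$-module $\fg$ is locally finite. The vector $\mathsf f_j$ has $\mathsf h_i$-weight $-c_{ij}$, and $[\mathsf e_i,\mathsf f_j]\in\fg_{[\lambda_i-\lambda_j]}=0$. This gives $c_{ij}\in\Z_{\le0}$ and \eqref{eq:Serre}. Symmetrizability is clear from \eqref{eq:C}.

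The group $W^\circ$ preserves the set of positive roots of $\bI$. An element fixing all $\lambda_j$ keeps the other positive roots positive too, so it is trivial. Since $\br_i\lambda_j=\lambda_j-c_{ij}\lambda_i$, we get $W^\circ\cong W_{\fI}$, compatibly with the generators.

If $C$ is of finite type, it has no entry $\le-4$, so $\J=\fI$. Let $w^\circ$ be the longest element of $W^\circ$. Then $w^\circ\bw$ makes every simple root of $\I$ negative, so $\I$ is of finite type.
\end{proof}

We now apply Sections~\ref{sec:category} and~\ref{sec:split} to this matrix $C$.

\begin{proposition}\label{prop:reduction}
If $\beta\in\Br(W^\circ)$ acts trivially on $\Ui$, then $\beta S_j$ is a shift of $S_j$ for every $j\in\J$.
\end{proposition}
\begin{proof}
Give $\fg_{[-\mu]}$, for $\mu=\sum_j\mu_j\ov\alpha_j$, the auxiliary degree $\sum_{j\notin\fI}\mu_j$. All $\phi[n]$ preserve this degree. Let $Q$ be the quotient of $U(\fu)$ by the ideal spanned by the elements of auxiliary degree at least two.

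Let $\mathfrak n_C^-$ be the negative part of the Kac--Moody algebra of $C$, with generators $f_j^C$. There is an algebra homomorphism
\[
\iota:U(\mathfrak n_C^-)\longrightarrow Q,\qquad f_j^C\longmapsto\mathsf f_j.
\]
Indeed, the Serre relation indexed by $(i,j)$ holds by \eqref{eq:Serre} if $i\in\fI$. If $i\notin\fI$, it has auxiliary degree at least two, unless $j\in\fI$ and $c_{ij}=0$. In that case it is the relation indexed by $(j,i)$.

For $i\in\fI$, put $n_i=\exp(\ad\mathsf f_i)\exp(-\ad\mathsf e_i)\exp(\ad\mathsf f_i)$. By Lemma~\ref{lem:triple}, $n_i\in\cG_i$. Let $\phi_i$ be the specialization at $q=1$ of the operator $\Sigma_i$ attached to $C$. The space $U(\mathfrak n_C^-)$ is spanned by elements $(f_i^C)^rx$, where $x$ is a product of elements $(\ad f_i^C)^m(f_j^C)$ with $j\neq i$. On these,
\[
\phi_i\bigl((f_i^C)^rx\bigr)=t_i^{-1}(x)\,(f_i^C)^r,
\]
where $t_i^{-1}$ is given by \eqref{eq:Tits} for $C$. The vectors $f_j^C$ and $\mathsf f_j$ are highest weight vectors of the same weight, for the two $\mathfrak{sl}_2$-triples indexed by $i$. So $t_i^{-1}$ and $n_i$ act on the strings through them by the same formula. Also $n_i\vartheta(\mathsf f_i)=\mathsf f_i$. Hence $\iota\phi_i=\phi[n_i]\iota$.

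By Lemma~\ref{lem:special}, it follows that $\iota\phi_\beta^{-1}=G\iota$, for an operator $G$ on $Q$ preserving the restricted grading. Let $b=\mathsf s_\beta(F_j)$, of weight $-\sum_k\nu_k\alpha_k$. By Proposition~\ref{prop:leading}, the component of weight $-\alpha_j$ of $\phi_\beta^{-1}(\cl b)$ is $f_j^C$. The $\lambda_k$ are linearly independent, so $G\iota(\cl b)$ has the nonzero component $\mathsf f_j$ in degree $-\lambda_j$. But $G\iota(\cl b)$ is homogeneous of degree $-\sum_k\nu_k\lambda_k$. Therefore $b$ has weight $-\alpha_j$.

By Theorem~\ref{thm:leading}, $\dv H^\bullet(\beta S_j)=\alpha_j$. Each $H^m(\beta S_j)$ is invariant, so exactly one of them is nonzero, and it is $S_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{The kernel of the $\mathrm i$braid group action}\label{sec:faithful}

Only the powers of $\Delta$ in finite type remain to be examined.

\subsection{The longest element}

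\begin{proposition}\label{prop:Delta}
Let the diagram be irreducible of finite type, with $\wI\ne\emptyset$. Write the longest element of $W$ as $w_0=-\tau_0$.
\begin{enumerate}
\item If the diagram is split, then $\TT_\Delta(B_i)=B_{\tau_0i}$ for all $i$, and $\tTT_\Delta$ has order two.
\item Otherwise, $\TT_\Delta$ has infinite order.
\end{enumerate}
\end{proposition}
\begin{proof}
The longest element of $W^\circ$ is $w_0\bw=\tau_0\tau\theta$. For $i\in\wI$ we have $\Delta=\dot w\,\dot\br_i$, where $w=w_0\bwi\in W^\circ$. This element sends $\alpha_k$ to $\alpha_{\tau_0\tau_ik}$ for $k\in\bIi$, so Theorem~\ref{thm:LZ}(2) applies to it.

(1) Put $z_i=\vs_i^{-1}\widetilde k_i$, so that $\pi(z_i)=1$. The braid group acts on the monomials in the $z_i$ through the action of $W$ on the root lattice. Theorem~\ref{thm:LZ} gives $\tTT_i(B_i)=B_iz_i^{-1}$. Hence
\[
\tTT_\Delta(B_i)=B_{\tau_0i}z_{\tau_0i}^{-1},\qquad\tTT_\Delta(z_i)=z_{\tau_0i}^{-1}.
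\]
Both assertions follow.

(2) Write $\doteq$ for equality up to a nonzero scalar, and put $i^*=\tau_0\tau i$. By \eqref{eq:Phi} and Theorem~\ref{thm:LZ},
\[
\TT_\Delta(B_i)\doteq T_{\bw}^2(B_{i^*})K_{(1+\theta)\alpha_{i^*}}^{-1},\qquad
\TT_\Delta(K_{(1+\theta)\alpha_i})=K_{(1+\theta)\alpha_{i^*}}.
\]
Suppose $\TT_\Delta^{2n}=\id$ with $n>0$. Iterating these formulas and applying $\psi$, we get
\begin{equation}\label{eq:power}
T_{\bw}^{4n}(F_i)\doteq F_iK_{(1+\theta)\alpha_i}^{2n}\qquad(i\in\wI).
\end{equation}
The left side lies in $\U_\bullet\U^-$. So $(1+\theta)\alpha_i\in\Z\bI$, which means $\tau i=i$, for all $i\in\wI$. The diagram is irreducible and not split, so some $i\in\wI$ is adjacent to some $k\in\bI$.

Let $\eta$ be a highest weight vector of a simple $\U$-module with regular dominant highest weight $\lambda$. Let $T_{\bw}$ act on this module compatibly. By \cite[5.2.2]{Lus93}, $T_{\bw}^2$ multiplies a $\U_\bullet$-highest weight vector of weight $\mu$ by $\pm q^{(\mu,2\rho_\bullet)}$. Here $2\rho_\bullet$ is the sum of the positive roots of $\bI$. By \eqref{eq:longest}, $T_{\bw}^2(F_k)=q_k^{-2}F_kK_k^2$.

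The weight space of weight $\lambda-\alpha_i-\alpha_k$ has basis $F_kF_i\eta$, $F_iF_k\eta$. It contains two eigenlines of $T_{\bw}^2$: the line through $F_kF_i\eta$, and the kernel of $E_k$. The ratio of the two eigenvalues is $\pm q^{2(\alpha_k,\lambda-\alpha_i)}$, which is not a root of unity. So these are the only eigenlines of $T_{\bw}^{4n}$ in this weight space. The vector $F_iF_k\eta$ lies on neither, yet it is an eigenvector by \eqref{eq:power}. This is a contradiction.
\end{proof}

\subsection{Faithfulness}

\begin{theorem}\label{thm:kernel}
For an irreducible admissible Satake diagram which is not split of finite type, $\Br(W^\circ)$ acts faithfully on $\tUi$ and on $\Ui$. In irreducible split finite type, the kernels of these two actions are $\langle\Delta^2\rangle$ and the center of $\Br(W^\circ)$, respectively.
\end{theorem}
\begin{proof}
We may assume $\fI\ne\emptyset$. The kernel for $\tUi$ is contained in the kernel for $\Ui$. Let $\beta\ne1$ act trivially on $\Ui$. By Proposition~\ref{prop:reduction} and Corollary~\ref{cor:shifts}, the matrix \eqref{eq:C} is of finite type and $\beta$ is a power of $\Delta_\J$. By Lemma~\ref{lem:C}, $\I$ is of finite type, so $\Delta_\J=\Delta$. By Proposition~\ref{prop:Delta}(2), the diagram is split.

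In that case, Proposition~\ref{prop:Delta}(1) shows that the kernel for $\tUi$ is $\langle\Delta^2\rangle$. It also shows that the kernel for $\Ui$ is $\langle\Delta\rangle$ if $\tau_0=\id$, and $\langle\Delta^2\rangle$ otherwise. This subgroup is the center of the braid group \cite{BS72}.
\end{proof}

\begin{theorem}\label{thm:Lusztig}
Let $\U$ be the quantum group of a symmetrizable generalized Cartan matrix, and let $e=\pm1$. Each of the families $(T'_{i,e})_{i\in\I}$ and $(T''_{i,e})_{i\in\I}$ defines an injective homomorphism $\Br(W)\to\Aut(\U)$.
\end{theorem}
\begin{proof}
We may assume that $\I$ is connected. The four families are conjugate under $\sigma$ and the bar involution, so it suffices to treat $T'_{i,-1}$.

Consider the diagram $\I\sqcup\tau\I$ without black nodes, in which $\tau$ exchanges the two copies. It is irreducible and not split, and its relative Weyl group is $W$. Its iquantum group is isomorphic to $\U$ by
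\[
F_i\longmapsto B_i,\qquad E_i\longmapsto-q_iB_{\tau i},\qquad K_i\longmapsto K_iK_{\tau i}^{-1};
\]
cf.\ \cite[\S4.4]{WZ23}. Evaluating \eqref{eq:Phi} on the generators shows that this isomorphism carries $T'_{i,-1}$ to $\TT_i$. Now apply Theorem~\ref{thm:kernel}.
\end{proof}

\end{document}
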